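\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=2.9cm,vmargin=3.4cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coroll}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exam}[thm]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\ol}{\overline}
\newcommand{\tb}{\textbf}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\area}{area}
\renewcommand{\labelenumi}{(\roman{enumi})}

\title{A sharp symplectic camel theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

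\begin{document}
\maketitle

\begin{abstract}
The symplectic camel theorem says which balls can be moved through a round hole in a wall. We answer the same question for all convex toric domains in $\R^{2n}$, including all ellipsoids and polydisks: such a domain passes if and only if its $(n-1)$-st Ekeland--Hofer capacity is smaller than the capacity of the hole. The proof rests on two results about arbitrary compact sets. Every Ekeland--Hofer capacity obstructs passage, and certain large holes can be exchanged for much smaller ones. It follows that from dimension six on, a domain may pass through a hole although it does not embed into the cylinder over that hole. We also obtain obstructions to symplectophagy for sets which need not commute.
\end{abstract}

\tableofcontents

\section{Introduction and main results}\label{s:intro}

Gromov's nonsqueezing theorem \cite{Gr} and the symplectic camel theorem \cite{EG,MT,Vi} are two of the oldest forms of symplectic rigidity. Both concern a ball, and they give the same bound. The first has grown into a detailed theory of embeddings of ellipsoids, polydisks and other toric domains. The second has remained mostly a statement about balls, or about the first capacity of a set. Recently Dickstein, Ganor and Zapolsky \cite{DGZ} returned to the question of when one set can be moved through a narrow part of another. They introduced a class of such motions, called symplectophagies, and found obstructions to them in the case of commuting sets.

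In this paper we solve the classical camel problem for all convex toric domains in all dimensions. The answer is a \emph{higher} Ekeland--Hofer capacity, whose number depends on the dimension. This is unexpected from the point of view of embeddings: Hind and Kerman \cite{HK} showed that for the corresponding squeezing problem the Ekeland--Hofer capacities are not sharp. Thus the two problems, which agree for a ball and a round hole, are different in general. The main technical novelty is Theorem \ref{thm:exchange}, a construction which moves a set through a hole without squeezing it.

\subsection{Definition and examples}\label{ss:def}

Throughout, $n\geq2$ and $m=n-1$. We write points of $\C^n=\C^m\times\C$ as $(w,x+iy)$. The \tb{wall} is the hyperplane $\Pi=\{x=0\}=\C^m\times i\R$. In any dimension $d$ we use the moment map
$$\mu(z)=\pi(|z_1|^2,\dots,|z_d|^2)\in\R^d_{\geq0}\,,$$
the open ball $B^{2d}(R)=\{\sum\mu_j<R\}$ of capacity $R$, and the closed ellipsoids and polydisks
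$$E(a_1,\dots,a_d)=\{\textstyle\sum\mu_j/a_j\leq1\}\,,\qquad P(a_1,\dots,a_d)=\{\mu_j\leq a_j\text{ for all }j\}\,.$$

\begin{defin}\label{def:pass}
A compact set $K\subset\C^n$ \tb{passes through} an open set $H\subset\C^m$, called the \tb{hole}, if there is a smooth path $(\phi_t)_{t\in[0,1]}$ of symplectomorphisms of $\C^n$ such that
\begin{itemize}
\item $\phi_0(K)\subset\{x<0\}$ and $\phi_1(K)\subset\{x>0\}$;
\item $\phi_t(K)\cap\Pi\subset H\times i\R$ for all $t$.
\end{itemize}
We call $(\phi_t)$ a \tb{passage}, and the compact set $\bigcup_t\phi_t(K)$ its \tb{trace}.
\end{defin}

\begin{rem}\label{rem:basic}\phantom{M}
\begin{enumerate}
\item The notion is unchanged if we apply a symplectomorphism of $\C^n$ to $K$, or one of $\C^m$ to $H$. Since the trace is compact, if $K$ passes through $H$, then a compact neighborhood of $K$ passes through a relatively compact open subset of $H$.
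\item One may require $\phi_0,\phi_1$ to be translations. Indeed, by the Alexander trick $\phi_0$ is joined to a translation by a path of symplectomorphisms. Composing this path with suitable translations in $x$ keeps the image of $K$ in $\{x<0\}$. The same applies to $\phi_1$.
\item Composing a passage with $(w,x+iy)\mapsto(w,\lambda x+iy/\lambda)$, $\lambda\gg1$, makes $|y|$ as small as we wish on the trace. Hence passing through $B^{2n-2}(R)$ is the same as passing through the classical round hole $\Pi\cap B^{2n}(R)$.
\end{enumerate}
\end{rem}

\begin{exam}\label{ex:squeeze}
If a symplectomorphism of $\C^n$ squeezes $K$ into the cylinder $H\times\C$, then $K$ passes through $H$: squeeze it and translate it in $x$.
\end{exam}

\begin{exam}
The camel theorem states that the closed ball of capacity $a$ passes through $B^{2n-2}(R)$ only if $a<R$. In this case Example \ref{ex:squeeze} is optimal.
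\end{exam}

\paragraph*{Organization of the paper} Section \ref{ss:main} contains the main results, and Section \ref{ss:tools} the two general theorems on which they rest. Earlier work is discussed in Section \ref{ss:discussion}. In Section \ref{s:EH} we recall the Ekeland--Hofer capacities. The main results are deduced in Section \ref{s:proofs}, and the two general theorems are proved in Section \ref{s:technical}.

\subsection{Main results}\label{ss:main}

A \tb{convex toric domain} in $\C^d$ is a set $X_\Omega=\mu^{-1}(\Omega)$, where $\Omega$ is the intersection of $\R^d_{\geq0}$ with a compact convex neighborhood of $0\in\R^d$ which is invariant under changing the signs of the coordinates. Ellipsoids and polydisks are examples. For $v\in\R^d_{\geq0}$ put $h_\Omega(v)=\max_{I\in\Omega}\langle v,I\rangle$ and $|v|=\sum v_j$. We denote the Ekeland--Hofer capacities by $c_1\leq c_2\leq\dots$. For convex toric domains they are given by the formula of Gutt and Hutchings \cite{GH} (see Section \ref{ss:toric}):
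\begin{equation}\label{eq:formula}
c_k(X_\Omega)=\min\{h_\Omega(v)\,|\,v\in\Z^d_{\geq0}\,,\ |v|=k\}\,.
\end{equation}

\begin{thm}\label{thm:main}
A convex toric domain $X\subset\C^n$ passes through the round hole $B^{2n-2}(R)$ if and only if
$$c_{n-1}(X)<R\,.$$
More generally, let $k_1,\dots,k_r$ be positive integers with sum $k\leq n-1$. Then $X$ passes through
$$B^{2k_1}(R_1)\times\dots\times B^{2k_r}(R_r)\times\C^{n-1-k}$$
if and only if $c_{k_j}(X)<R_j$ for all $j$.
\end{thm}

\begin{exam}
Let $a_1\leq\dots\leq a_n$. The polydisk $P(a_1,\dots,a_n)$ passes through the round hole of capacity $R$ if and only if $(n-1)a_1<R$. The ellipsoid $E(a_1,a_2,a_3)$ does so if and only if $\min(2a_1,a_2)<R$.
\end{exam}

For polydisks and ellipsoids we can treat further holes.

\begin{thm}\label{thm:main2}\phantom{M}
\begin{enumerate}
\item Let $Y\subset\C^{m}$ be a convex toric domain and $a=\min_ja_j$. Then $P(a_1,\dots,a_n)$ passes through $\Int Y$ if and only if $\Int Y$ contains the cube $P(a,\dots,a)\subset\C^m$.
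\item Let $Y=E(b_1,\dots,b_m)$, where all the ratios $b_{j+1}/b_j$ are integers. An ellipsoid $X=E(a_1,\dots,a_n)$ passes through $\Int Y$ if and only if $c_k(X)<c_k(Y)$ for all $k$.
\end{enumerate}
\end{thm}

The next result shows that the converse of Example \ref{ex:squeeze} is false, even for balls.

\begin{thm}\label{thm:main3}\phantom{M}
\begin{enumerate}
\item Let $2<R<3$ and let $S$ be large. Then $P(1,S,S)$ passes through $B^4(R)$, but has no symplectic embedding into $B^4(R)\times\C$. For every $n\geq3$ the same holds for $P(1,S,\dots,S)\subset\C^n$ and the hole $\Int P(R,\dots,R)$, where $1<R<2$.
\item For every $\epsilon>0$ there is a bounded star-shaped open set $H\subset\C^2$ of volume less than $\epsilon$, such that the closed ball of capacity $1$ in $\C^3$ passes through $H$, while $B^6(\epsilon)$ has no symplectic embedding into $H\times\C$.
\end{enumerate}
\end{thm}

Finally we turn to the setting of \cite{DGZ}. Let $A,B\subset\C^m$ be compact. A \tb{weak symplectophagy} of $B$ into $A$ is a Hamiltonian isotopy $(\phi_t)_{t\in[0,1]}$ with $\phi_0=\id$, $\phi_1(B)\subset A$, and $\phi_t(B)\subset A\cup B$ for all $t$. The sets \tb{commute} if they are the zero sets of two Poisson commuting smooth functions. We show that a weak symplectophagy gives a passage in two more dimensions. Let $D_T=\{|x|\leq\frac12,\ |y|\leq\frac T2\}\subset\C$, a rectangle of area $T$.

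\begin{thm}\label{thm:main4}
Assume that there is a weak symplectophagy of $B$ into $A$. Let $X,Y\subset\C^m$ be convex toric domains with $X\subset B$.
\begin{enumerate}
\item Let $U\supset A\cap B$ be open. Let $f$ be a compactly supported smooth function with $f\leq-1$ on $B\setminus U$ and $f\geq1$ on $A\setminus U$, and let $\psi^s$ be its Hamiltonian flow. Then for every $T>0$ the set $B\times D_T$ passes through $H_T=\bigcup_{|s|\leq T/2}\psi^s(U)$. If $H_T\subset Y$ for some $T>c_k(X)$, then $c_k(X)<c_k(Y)$.
\item If $A,B$ commute, then $B\times D_T$ passes through every open neighborhood of $A\cap B$, for every $T$. If moreover $A\cap B\subset Y$, then $c_k(X)\leq c_k(Y)$ for all $k$.
\end{enumerate}
\end{thm}

\begin{rem}
A function $f$ as in (i) always exists, so (i) is an obstruction for arbitrary compact sets. The non-commuting case is raised in \cite[Section 1.5]{DGZ}. Item (ii) gives new obstructions for commuting sets as well. Take $B=P(1,1)$, and let $A$ be the union of $\ol{B^4(R)}$, $1\leq R<2$, with any compact toric set disjoint from $B$. Since $c_2(B)=2>R$, there is no weak symplectophagy of $B$ into $A$. The inequality of \cite[Theorem 1.19]{DGZ} does not detect this, because the Gromov width of $B$ and the displacement energy of $A\cap B$ both equal $1$.
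\end{rem}

\subsection{Obstructions and constructions}\label{ss:tools}

The main results follow from two theorems, one rigid and one flexible. In both, $K\subset\C^n$ is an arbitrary compact set.

\begin{thm}[Obstruction]\label{thm:obstruction}
Let $v\in\Z^m_{\geq0}$ be nonzero and $R>0$. If $K$ passes through $\{w\,|\,\langle v,\mu(w)\rangle<R\}$, then $c_{|v|}(K)<R$. In particular, by \eqref{eq:formula}, if $K$ passes through the interior of a convex toric domain $Y\subset\C^m$, then
$$c_k(K)<c_k(Y)\quad\text{for all }k\,.$$
\end{thm}

Call $U\subset\R^m_{\geq0}$ a \tb{lower set} if $I\in U$ and $0\leq I'\leq I$, coordinatewise, imply $I'\in U$. Openness of subsets of $\R^m_{\geq0}$ is understood relative to $\R^m_{\geq0}$. For a map $\sigma$ defined on $\{1,\dots,m\}$ we write $I_\sigma=(I_{\sigma(1)},\dots,I_{\sigma(m)})$.

\begin{thm}[Exchange of holes]\label{thm:exchange}
Let $\sigma$ be any map of $\{1,\dots,m\}$ to itself. Let $U,U'\subset\R^m_{\geq0}$ be open, where $U'$ is a lower set and $I_\sigma\in U$ for all $I\in U'$. If $K$ passes through $\mu^{-1}(U')$, then it passes through $\mu^{-1}(U)$.
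\end{thm}

The point is that $\sigma$ need not be injective. For instance, taking $\sigma\equiv1$ we see that \emph{exactly the same compact sets pass through the infinite cylinder $B^2(R)\times\C^{m-1}$ and through the cube $B^2(R)^m$}. We will mostly use the theorem in the following form.

\begin{coroll}\label{cor:sigma}
Let $U\subset\R^m_{\geq0}$ be an open lower set. If there is a map $\sigma\colon\{1,\dots,m\}\to\{1,\dots,n\}$ with $I_\sigma\in U$ for all $I\in\mu(K)$, then $K$ passes through $\mu^{-1}(U)$.
\end{coroll}
\begin{proof}
Since $m<n$, after permuting the coordinates of $\C^n$ we may assume that $\sigma$ omits the value $n$. Then $U'=\{I\in\R^m_{\geq0}\,|\,I_\sigma\in U\}$ is an open lower set and $K\subset\mu^{-1}(U')\times\C$. Apply Example \ref{ex:squeeze} and Theorem \ref{thm:exchange}.
\end{proof}

\subsection{Discussion}\label{ss:discussion}

The camel theorem is due to Eliashberg and Gromov \cite{EG}. Proofs were given by McDuff and Traynor \cite{MT}, in dimension four, and by Viterbo \cite{Vi}. There are Lagrangian and coisotropic versions due to Th\'eret \cite{Th}, Bustillo \cite{Bu} and Opshtein \cite{Op}. As far as we know, the quantitative obstructions in this literature all involve a first capacity, and so they cannot stop a subset of $B^2(a)\times\C^{n-1}$ at a round hole of capacity $R>a$. For $n=2$, Theorem \ref{thm:main} follows at once from the classical theorem. For $n\geq3$ both of its directions appear to be new.

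Guth \cite{Gu} discovered that $P(1,S,S)$ embeds into $B^4(R)\times\C$ with $R$ independent of $S$. The Ekeland--Hofer capacities give $R\geq2$ for this problem, and $R\geq1$ if the ball is replaced by the cube $P(R,R)$. Hind and Kerman \cite{HK} proved that the true thresholds are $3$ and $2$. Our results show that the Ekeland--Hofer values are the true thresholds of the camel problem.

Several ideas in the proofs are borrowed. Theorem \ref{thm:exchange} uses Traynor's way of passing from disks to action-angle coordinates \cite{Tr}, in the form given by Schlenk \cite{Sch}. It also uses the idea behind Polterovich's embedding of a large ball into $\mathbb T^2\times\R^2$, described in \cite{Gu}: wind a set around a torus, and separate the layers in an additional plane. What is added here is that the cost of separating the layers can be paid entirely away from the wall. The proof of Theorem \ref{thm:obstruction} is a parametric version of the linking argument of Ekeland and Hofer \cite{EH}. Trading the time of the isotopy for the coordinate normal to the wall goes back to Viterbo \cite{Vi}.

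We do not know whether Theorem \ref{thm:main2}(ii) holds for all ellipsoidal holes, nor what the threshold is for a general convex body at a round hole in dimension at least six.

\section{Ekeland--Hofer capacities}\label{s:EH}

\subsection{Compact sets}\label{ss:EHdef}

We follow \cite{EH}; see \cite[Chapter 3]{HZ} for the analytic background. Let $\mathbb E$ be the Hilbert space of loops $z(\tau)=\sum_{j\in\Z}e^{2\pi ij\tau}z_j$, $z_j\in\C^n$, with finite norm $\|z\|^2=|z_0|^2+2\pi\sum|j||z_j|^2$. It splits as $\mathbb E^-\oplus\mathbb E^0\oplus\mathbb E^+$ according to the sign of $j$, and we write $z=z^-+z^0+z^+$. The circle acts by shifting $\tau$, with fixed set $\mathbb E^0=\C^n$. The inclusion $\iota\colon\mathbb E\to L^2$ is compact. Let $S^+$ be the unit sphere of $\mathbb E^+$. The symplectic area of a loop is
$$\area(z)=\pi\sum_jj|z_j|^2=\tfrac12\big(\|z^+\|^2-\|z^-\|^2\big)\,.$$

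A smooth function $G\colon\C^n\to[0,\infty)$ is \tb{admissible} for a compact set $K$ if it vanishes near $K$ and equals $b|z|^2$ outside a compact set, where $b>\pi$ and $b\notin\pi\Z$. Its action functional
$$\cA_G(z)=\area(z)-\int_0^1G(z(\tau))\,d\tau$$
is $S^1$-invariant and of class $C^1$, with globally Lipschitz gradient
\begin{equation}\label{eq:gradient}
\nabla\cA_G(z)=z^+-z^--\iota^*\nabla G(z)\,.
\end{equation}
Its critical points are the $1$-periodic orbits of $G$.

Write $H^*_{S^1}(\mathrm{pt};\Q)=\Q[u]$, $\deg u=2$. The \tb{Fadell--Rabinowitz index} $\ind Z$ of an invariant set $Z\subset\mathbb E$ is the supremum of those $k$ for which $u^{k-1}\neq0$ in the equivariant Alexander--Spanier cohomology of $Z$, and $\ind\varnothing=0$. An equivariant continuous map $Z\to Z'$ gives $\ind Z\leq\ind Z'$, and every closed invariant set has an invariant neighborhood of the same index \cite{FR}.

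Ekeland and Hofer define a group $\Gamma$ of equivariant homeomorphisms of $\mathbb E$. We only need to know that each $h\in\Gamma$ is the identity outside a bounded set and has the form
\begin{equation}\label{eq:Gamma}
h(z)=e^{\gamma^+(z)}z^++z^0+e^{\gamma^-(z)}z^-+\kappa(z)\,,
\end{equation}
where the real functions $\gamma^\pm$ are bounded on bounded sets and $\kappa$ is \tb{compact}, that is, it maps bounded sets to precompact sets. Then
$$c_k(K)=\inf_G\,\inf_\xi\,\sup_\xi\cA_G\,,$$
where $G$ is admissible for $K$, and $\xi\subset\mathbb E$ runs over the invariant sets with $\ind(h(\xi)\cap S^+)\geq k$ for all $h\in\Gamma$. We use the following properties, all from \cite{EH}.
\begin{itemize}
\item $c_k$ is monotone under inclusions, invariant under symplectomorphisms of $\C^n$, and $c_k(\lambda K)=\lambda^2c_k(K)$.
\item If $K$ is a smooth star-shaped domain, then $c_k(K)$ is the action of a closed characteristic on $\partial K$, possibly multiply covered.
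\item $c_k(E(a_1,\dots,a_n))$ is the $k$-th smallest of the positive integer multiples of $a_1,\dots,a_n$, counted with repetitions, and $c_k(P(a_1,\dots,a_n))=k\min_ja_j$.
\end{itemize}

\subsection{Convex toric domains}\label{ss:toric}

Gutt and Hutchings \cite{GH} proved \eqref{eq:formula} for their own capacities, and the comparison of these with the Ekeland--Hofer capacities is the subject of \cite{GR}. So as to rely only on the properties above, we include a direct argument.

\begin{prop}
Formula \eqref{eq:formula} holds for every convex toric domain $X_\Omega\subset\C^d$.
\end{prop}
\begin{proof}
Let $M$ be the right-hand side of \eqref{eq:formula}, attained at $v$. For $v'=v+(\epsilon,\dots,\epsilon)$, the domain $X_\Omega$ lies in the ellipsoid $\{\langle v',\mu\rangle\leq h_\Omega(v')\}$, whose $k$-th capacity is at most $h_\Omega(v')$. Letting $\epsilon\to0$ gives $c_k(X_\Omega)\leq M$.

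By monotonicity and scaling, $c_k(X_\Omega)$ is continuous in $\Omega$. We claim that it belongs to the set $h_\Omega(\Z^d_{\geq0})$, which is finite in each bounded interval. By approximation we may assume that $\Omega=\{N\leq1\}\cap\R^d_{\geq0}$ for a norm $N$ which is smooth away from $0$ and even in each variable. The flow of $N\circ\mu$ rotates $z_j$ with frequency $\partial_jN(I)\geq0$, where $I=\mu(z)$, and this frequency vanishes if $I_j=0$. So a closed orbit of period $T$ on $\partial X_\Omega$ has $T\nabla N(I)\in\Z^d_{\geq0}$. Its action is $\langle T\nabla N(I),I\rangle=h_\Omega(T\nabla N(I))$, which proves the claim.

Suppose that $c_k(X_\Omega)<M$. Choose $c\notin h_\Omega(\Z^d_{\geq0})$ with $\max\{c_k(X_\Omega),\frac{k-1}kM\}<c<M$. For $0\leq\lambda\leq M/k$ let $\Omega_\lambda$ be the convex hull of $\Omega\cup[0,\lambda]^d$, so that $h_{\Omega_\lambda}(v)=\max\{h_\Omega(v),\lambda|v|\}$. For integral $v$ this never equals $c$: if $|v|\geq k$ it is at least $M$, and if $|v|<k$ then $\lambda|v|<c$. By the claim and by continuity, $c_k(X_{\Omega_\lambda})<c$ for all these $\lambda$. But $X_{\Omega_{M/k}}$ contains the cube $P(M/k,\dots,M/k)$, whose $k$-th capacity is $M>c$. This is a contradiction.
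\end{proof}

\section{Proofs of main results}\label{s:proofs}

In this section we assume Theorems \ref{thm:obstruction} and \ref{thm:exchange}.

\subsection{Proof of Theorem \ref{thm:main}}

Let $S_1,\dots,S_r\subset\{1,\dots,m\}$ be the disjoint blocks of coordinates of the $r$ balls. The hole is $\mu^{-1}(U)$ for the open lower set
$$U=\{I\,|\,\textstyle\sum_{l\in S_j}I_l<R_j\text{ for all }j\}\,.$$
If $X=X_\Omega$ passes through it, then Theorem \ref{thm:obstruction}, applied to the indicator vector of $S_j$, gives $c_{k_j}(X)<R_j$.

Conversely, assume these inequalities. By \eqref{eq:formula} there are $v^j\in\Z^n_{\geq0}$ with $|v^j|=k_j$ and $h_\Omega(v^j)<R_j$. Define $\sigma$ on $S_j$ so that it takes each value $\nu\in\{1,\dots,n\}$ exactly $v^j_\nu$ times, and arbitrarily outside the blocks. For $I\in\Omega$ we have
$$\sum_{l\in S_j}I_{\sigma(l)}=\langle v^j,I\rangle<R_j\,.$$
Thus $I_\sigma\in U$, and Corollary \ref{cor:sigma} applies.\qed

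\subsection{Proof of Theorem \ref{thm:main2}}

Write $Y=X_\Omega$. Then $\Int Y=\mu^{-1}(U)$ for the open lower set $U=\bigcup_{0<\lambda<1}\lambda\Omega$.

(i) If $(a,\dots,a)\in U$, apply Corollary \ref{cor:sigma} to the constant map $\sigma$ whose value $\nu$ satisfies $a_\nu=a$. Conversely, suppose that the polydisk passes through $\Int Y$. By Remark \ref{rem:basic}(i) it passes through $\Int X_{\lambda\Omega}$ for some $\lambda<1$. Theorem \ref{thm:obstruction} gives $a|v|\leq h_{\lambda\Omega}(v)$ for all $v\in\Z^m_{\geq0}$, and hence for all $v\in\R^m_{\geq0}$ by homogeneity and continuity. Since $\lambda\Omega$ is a compact convex lower set, this means that $(a,\dots,a)\in\lambda\Omega\subset U$.

(ii) The condition is necessary by Theorem \ref{thm:obstruction}. Assume that it holds. By Corollary \ref{cor:sigma} it suffices to find $\sigma\colon\{1,\dots,m\}\to\{1,\dots,n\}$ with
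\begin{equation}\label{eq:bins}
\sum_{l\,:\,\sigma(l)=\nu}\frac1{b_l}<\frac1{a_\nu}\quad\text{for all }\nu\,,
\end{equation}
for then $\sum_lI_{\sigma(l)}/b_l<1$ for all $I\in\mu(X)$. Suppose that $\sigma$ has been defined on $\{1,\dots,j-1\}$ so that \eqref{eq:bins} holds. Consider the integers
$$n_\nu=\sum_{l<j,\ \sigma(l)=\nu}\frac{b_j}{b_l}\,,\qquad k=1+\sum_\nu n_\nu=\sum_{l\leq j}\frac{b_j}{b_l}\,.$$
Using the vector $(b_j/b_1,\dots,b_j/b_j,0,\dots,0)$ in \eqref{eq:formula} we get $c_k(Y)\leq b_j$, and so $c_k(X)<b_j$. By \eqref{eq:formula} again, there is $v\in\Z^n_{\geq0}$ with $|v|=k$ and $v_\nu a_\nu<b_j$ for all $\nu$. Some $\nu$ satisfies $v_\nu\geq n_\nu+1$. We put $\sigma(j)=\nu$. Since $(n_\nu+1)/b_j<1/a_\nu$, condition \eqref{eq:bins} still holds.\qed

\subsection{Proof of Theorem \ref{thm:main3}}

(i) The passages exist by Theorem \ref{thm:main2}(i). Hind and Kerman \cite{HK} proved the following for $n\geq3$. If $R<3$ and $S$ is large enough, then $B^2(1)\times B^{2n-2}(S)$ has no symplectic embedding into $B^4(R)\times\C^{n-2}$. If $R<2$ and $S$ is large enough, it has none into $P(R,R)\times\C^{n-2}$. Since $P(1,S,\dots,S)$ contains $B^2(1)\times B^{2n-2}(S)$, the assertion follows.

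(ii) For small $\delta>0$ let $U=\{I_1<2,\ |I_1-I_2|<\delta\}\subset\R^2_{\geq0}$ and $H=\mu^{-1}(U)$. This set is bounded and star-shaped, and its volume is at most $4\delta$. The closed ball of capacity $1$ passes through $B^2(2)\times\C$ by translation. By Theorem \ref{thm:exchange} with $\sigma\equiv1$, it passes through $H$.

The closure of $U$ is a Delzant pentagon. The corresponding closed toric surface $N$ contains $H$, and is a one-point blow-up of a product of two spheres, one of which has area $2\delta$. A closed symplectic ball in $H\times\C$ embeds into $N\times\mathbb T^2$ for a large torus. In this six-manifold the class of the sphere of area $2\delta$ has Gromov--Witten invariant $1$ with one point constraint. Gromov's proof of the nonsqueezing theorem (\cite{Gr}, \cite[Section 9.3]{MS}) therefore bounds the capacity of the ball by $2\delta$. It remains to take $4\delta<\epsilon$.\qed

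\subsection{Proof of Theorem \ref{thm:main4}}

(i) Let $(\phi_t)$ be the weak symplectophagy. For the appropriate sign, the time-one map of the Hamiltonian $\pm yf(w)$ on $\C^n$ is
$$\Sigma(w,x+iy)=\big(\psi^{\pm y}(w),\ x+f(w)+iy\big)\,.$$
It maps $U\times D_T$ into $H_T\times\C$, the set $(B\setminus U)\times D_T$ into $\{x<0\}$, and the set $(A\setminus U)\times D_T$ into $\{x>0\}$.

The passage has three stages. First we translate $\Sigma(B\times D_T)$ in $x$, from far to the left to its actual position. Then we follow the path $\Sigma(\phi_t(B)\times D_T)$. Finally we translate $\Sigma(\phi_1(B)\times D_T)$ far to the right. Since $\phi_t(B)\subset A\cup B$ and $\phi_1(B)\subset A$, at every stage the wall is met only by points coming from $U\times D_T$. Hence $B\times D_T$ passes through $H_T$.

Now let $T>c_k(X)$ and $H_T\subset Y$. An area-preserving diffeomorphism of $\C$ maps the closed disk $D$ of area $c_k(X)$ into $D_T$, so $X\times D$ passes through $\Int Y$. The product $X\times D$ is a convex toric domain, and $c_k(X\times D)=c_k(X)$ by \eqref{eq:formula}. Theorem \ref{thm:obstruction} gives $c_k(X)<c_k(Y)$.

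(ii) Let $A,B$ be the zero sets of Poisson commuting functions $f_A,f_B$. After squaring we may assume these are nonnegative. Let $N$ be a bounded open neighborhood of $A\cap B$. Choose $\epsilon>0$ with $f_A+f_B>\epsilon$ on the compact set $(A\cup B\cup\ol N)\setminus N$. Put $U=N\cap\{f_A+f_B<\epsilon\}$, and let $f$ be a compactly supported function which equals $(f_B-f_A)/\epsilon$ near $A\cup B\cup\ol N$. Then $U$ and $f$ satisfy the assumptions of (i). An orbit of $f$ starting in $U$ preserves $f_A+f_B$ while it is in $\ol N$, so it cannot reach $\partial N$. Thus $H_T=U\subset N$ for all $T$. For the last assertion take $N=\Int(\lambda Y)$ and let $\lambda\searrow1$.\qed

\section{Exchange and obstruction}\label{s:technical}

\subsection{Proof of Theorem \ref{thm:exchange}}

We will construct a symplectic embedding of an arbitrarily large polydisk which preserves the function $x$ and maps the first hole into the second. Each coordinate plane whose index is not a value of $\sigma$ is wound many times around an angle coordinate, and the layers are separated using $y$. This forces the action coordinates to grow quickly with $|x|$, which does no harm, because only the points with $x=0$ are constrained.

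We use two standard facts from \cite{Sch}. First, for all $\rho,\epsilon>0$ there is a symplectic embedding
\begin{equation}\label{eq:strip}
(p,q)\colon\{z\in\C\,|\,|z|<\rho\}\to\big((0,\infty)\times(0,1),\,dp\wedge dq\big)\quad\text{with}\quad p(z)<\pi|z|^2+\epsilon\,,
\end{equation}
obtained by mapping concentric circles to nested, nearly rectangular loops \cite[Section 3.1]{Sch}. Second, by the extension after restriction principle, a symplectic embedding of an open polydisk into $\C^n$ agrees on any given compact subset with a symplectomorphism of $\C^n$.

\begin{prop}\label{prop:embedding}
Assume that $\sigma\circ\sigma=\sigma$. Let $\rho,\epsilon>0$, let $p$ be as in \eqref{eq:strip}, and let $\Delta\subset\C^n$ be the open polydisk with all radii equal to $\rho$. There is a symplectic embedding $\Phi\colon\Delta\to\C^n$ with $x\circ\Phi=x$, such that at each point $z=(w,iy)\in\Delta\cap\Pi$ we have
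$$p(w_{\sigma(l)})<\mu_l(\Phi(z))<p(w_{\sigma(l)})+3\epsilon\quad\text{for }l=1,\dots,m\,.$$
\end{prop}

\begin{proof}
Let $J$ be the image of $\sigma$, which is also its fixed set, and let $J'$ be the complement of $J$ in $\{1,\dots,m\}$. For $j\in J$ put $(p_j,q_j)=(p,q)(w_j)$, and for $l\in J'$ write $w_l=\xi_l+i\eta_l$. Together with $x,y$ these are Darboux coordinates on $\Delta$.

Put $\delta=\epsilon/\rho$. Choose real numbers $(\lambda_l)_{l\in J'}$ such that
\begin{equation}\label{eq:lambda}
\Big|\sum_{l\in J'}\lambda_lk_l\Big|\geq2\rho\quad\text{for all nonzero }k\in\Z^{J'}\text{ with }\max_l|k_l|\leq2\rho/\delta\,.
\end{equation}
A large multiple of a rationally independent tuple will do. Let $\Lambda=\sum_l|\lambda_l|$ and
$$g(x)=\epsilon+\sqrt{\epsilon^2+\Lambda^2x^2}\,.$$
On the target we use action-angle coordinates $w'_l=\sqrt{I_l/\pi}\,e^{2\pi i\theta_l}$, $1\leq l\leq m$, in which the symplectic form is $\sum dI_l\wedge d\theta_l+dx'\wedge dy'$. Define $\Phi$ by
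\begin{align*}
I_j&=p_j+g(x)\,, & \theta_j&=q_j-\frac1\delta\sum_{l\in J',\ \sigma(l)=j}\eta_l && (j\in J)\,,\\
I_l&=p_{\sigma(l)}+g(x)+\delta\xi_l+\lambda_lx\,, & \theta_l&=\frac{\eta_l}\delta && (l\in J')\,,\\
x'&=x\,, & y'&=y-g'(x)\sum_{j\in J}q_j-\frac1\delta\sum_{l\in J'}\lambda_l\eta_l\,.
\end{align*}
Since $|\delta\xi_l|<\epsilon$ and $g(x)>\epsilon+\Lambda|x|$, we have $I_l>p_{\sigma(l)}>0$ for every $l\in\{1,\dots,m\}$. So $\Phi$ is a well-defined smooth map. The upper bound on the wall follows from $g(0)=2\epsilon$.

Substitution gives
$$\sum_{l=1}^m\theta_l\,dI_l+y'\,dx'=\sum_{j\in J}q_j\,dp_j+\sum_{l\in J'}\eta_l\,d\xi_l+y\,dx\,.$$
Taking differentials, we see that $\Phi$ is symplectic.

It remains to show that $\Phi$ is injective. Consider two points of $\Delta$ with the same image. The left column shows that they have the same $x$, $p_j$ and $\xi_l$. Their real vectors $\theta$ differ by some $k\in\Z^m$. The number $q_j$ is the sum of the $\theta_l$ over all $l\in\sigma^{-1}(j)$, and it lies in $(0,1)$. Hence the two points have the same $q_j$. For $l\in J'$ their coordinates $\eta_l$ differ by $\delta k_l$, so $|k_l|<2\rho/\delta$. Since they have the same $y'$, their coordinates $y$ differ by $\sum_{l\in J'}\lambda_lk_l$. This difference is less than $2\rho$ in absolute value, so \eqref{eq:lambda} forces $k_l=0$ for all $l\in J'$. Thus the two points also have the same $\eta_l$ and $y$, and they coincide.
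\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exchange}]
Choose a permutation $\tau$ of $\{1,\dots,m\}$ with $\tau(j)\in\sigma^{-1}(j)$ for each value $j$ of $\sigma$. Then $\tau\circ\sigma$ is idempotent. Replacing $\sigma$ by $\tau\circ\sigma$ amounts to permuting the coordinates of $U'$, so by Remark \ref{rem:basic}(i) we may assume that $\sigma\circ\sigma=\sigma$.

Let $(\phi_t)$ be a passage of $K$ through $\mu^{-1}(U')$, with trace $\mathcal T$. The set
$$C=\{I\in\R^m_{\geq0}\,|\,I\leq\mu(w)\text{ for some }(w,iy)\in\mathcal T\cap\Pi\}$$
is compact, and it lies in $U'$ because $U'$ is a lower set. So $C_\sigma=\{I_\sigma\,|\,I\in C\}$ is a compact subset of $U$. Choose $\epsilon$ such that every point of $\R^m_{\geq0}$ within distance $4\epsilon$ of $C_\sigma$, in the maximum norm, lies in $U$. Choose $\rho$ with $\mathcal T\subset\Delta$, and let $\Phi$ be given by Proposition \ref{prop:embedding}.

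Let $z=(w,iy)\in\mathcal T\cap\Pi$. The vector $I$ with $I_l=\min\{p(w_l),\pi|w_l|^2\}$ lies in $C$, and $|I_l-p(w_l)|<\epsilon$ by \eqref{eq:strip}. Hence the first $m$ moment coordinates of $\Phi(z)$ are within $4\epsilon$ of $I_\sigma$, and $\Phi(z)\in\mu^{-1}(U)\times i\R$.

Let $\widehat\Phi$ be a symplectomorphism of $\C^n$ which agrees with $\Phi$ on $\mathcal T$. Since $x\circ\Phi=x$, the path $(\widehat\Phi\circ\phi_t)$ is a passage of $K$ through $\mu^{-1}(U)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:obstruction}}

A passage gives a family of conjugate Hamiltonians $G_t$. We will find a linear space $L$ of loops with the following property: each $z\in L$ has action less than $R$ for some $G_t$, where $t$ depends continuously on the mean value of $x$ along $z$. A gradient flow then carries all these loops into a sublevel set of the single functional $\cA_{G_1}$. The resulting map need not be injective, so we first extend the intersection property of Ekeland and Hofer to such maps.

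\subsubsection{An intersection lemma}

\begin{lemma}\label{lem:intersection}
Let $V\subset\mathbb E^+$ be an invariant subspace of real dimension $2k>0$, and let $L=\mathbb E^-\oplus\mathbb E^0\oplus V$. Let $\Psi\colon L\to\mathbb E$ be a continuous equivariant map such that:
\begin{enumerate}
\item $\Psi(z)=e^{\gamma(z)}z^-+\kappa(z)$, where $\gamma$ is bounded on bounded sets and $\kappa$ is compact;
\item $\|\Psi(z)\|\to\infty$ as $\|z\|\to\infty$;
\item the proper map $\Psi|_{\mathbb E^0}\colon\mathbb E^0\to\mathbb E^0$ has degree one.
\end{enumerate}
Then $\ind(\Psi(L)\cap S^+)\geq k$.
\end{lemma}

\begin{proof}
It suffices to show that the closed invariant set $Z=\Psi^{-1}(S^+)$ has index at least $k$. Suppose not. Then $Z$ has an open invariant neighborhood $N$ on which $u^{k-1}=0$. In particular $N$ contains no fixed points, that is, $N\cap\mathbb E^0=\varnothing$.

By (ii) there is an open ball $O\subset L$ around $0$ outside of which $\|\Psi\|>1$. Let $W_j\subset\mathbb E^-\oplus\mathbb E^0$ be the span of the Fourier modes $-j,\dots,0$, let $P_j$ be the orthogonal projection onto it, and put $L_j=W_j\oplus V$. Consider the compact invariant sets
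$$Y_j=\{z\in L_j\cap\ol O\,|\,P_j\Psi(z)=0,\ \|\Psi(z)^+\|\leq1\}\,,\qquad Z_j=\{z\in Y_j\,|\,\|\Psi(z)^+\|=1\}\,.$$
On $Y_j$ we have $z^-=-e^{-\gamma(z)}P_j\big(\kappa(z)^-\big)$. By (i), any sequence of points of $Y_j$ with $j\to\infty$ therefore has a convergent subsequence. Its limit $z$ satisfies $\Psi(z)\in\mathbb E^+$ and $\|\Psi(z)\|\leq1$, so $z\in O$. If the points lie in $Z_j$, then $z\in Z$. Hence we can fix $j$ so large that $Y_j\subset O$ and $Z_j\subset N$.

Let $\mathcal U=\{z\in L_j\cap O\,|\,\|\Psi(z)^+\|<1\}$ and $F=P_j\Psi\colon\mathcal U\to W_j$. The set $C=Y_j\setminus N$ is a compact subset of $\mathcal U$, and
$$\mathcal U\setminus C=(\mathcal U\setminus F^{-1}(0))\cup(\mathcal U\cap N)\,.$$
Lift $u^{k-1}$ to a class in $H^{2k-2}_{S^1}(\mathcal U,\mathcal U\cap N)$, and multiply it by the pullback under $F$ of the equivariant Thom class of $W_j$. With $d=\dim L_j=\dim W_j+2k$, the product lies in
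$$H^{d-2}_{S^1}(\mathcal U,\mathcal U\setminus C)\cong H^{d-2}_{S^1}(L_j,L_j\setminus C)\,.$$
Let $\alpha$ be its image in $H^{d-2}_{S^1}(L_j,L_j\setminus\ol O)$. This group vanishes by the Thom isomorphism, so $\alpha=0$.

Now restrict the construction to $\mathbb E^0$. We have $\mathcal U\cap\mathbb E^0=O\cap\mathbb E^0$ and $N\cap\mathbb E^0=\varnothing$, and $F=\Psi$ there. The Thom class of $W_j$ restricts on $\mathbb E^0$ to the Thom class $\vartheta$ of $\mathbb E^0$ times the Euler class $e$ of $W_j\cap\mathbb E^-$. By (iii), the restriction of $\alpha$ is
$$u^{k-1}e\,\vartheta\in H^*_{S^1}(\mathbb E^0,\mathbb E^0\setminus\ol O)=\Q[u]\,\vartheta\,.$$
All the weights of $W_j\cap\mathbb E^-$ are nonzero, so $e$ is a nonzero multiple of a power of $u$. Thus $\alpha\neq0$, a contradiction.
\end{proof}

\subsubsection{Completing the proof of Theorem \ref{thm:obstruction}}

Put $k=|v|$ and $Q(w,x+iy)=\langle v,\mu(w)\rangle$.

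\medskip\noindent\tb{Step 1: the Hamiltonians.} By Remark \ref{rem:basic}(i) there are $R'\in(0,R)$, a compact neighborhood $K'$ of $K$, and a passage $(\phi_t)$ of $K'$ through $\{Q<R'\}$. Let $\mathcal T$ be its trace. By compactness there is $\ell>0$ with
\begin{equation}\label{eq:thick}
\mathcal T\cap\{|x|\leq2\ell\}\subset\{Q<R'\}\,,\quad\phi_0(K')\subset\{x<-2\ell\}\,,\quad\phi_1(K')\subset\{x>2\ell\}\,.
\end{equation}
The rescaling of Remark \ref{rem:basic}(iii) multiplies $\ell$ by $\lambda$ and preserves $Q$. So we may assume that $\pi\ell^2\geq\max_{\mathcal T}Q$. Replacing $K,K'$ by their images under $\phi_1$, and $\phi_t$ by $\phi_t\circ\phi_1^{-1}$, we may assume that $\phi_1=\id$. This does not change $c_k(K)$. Finally, we cut off the generating Hamiltonian away from $\mathcal T$, so that all the $\phi_t$ are supported in one compact set.

Choose a continuous function $t\colon\R\to[0,1]$ with $t(s)=1$ for $s\leq-\ell$ and $t(s)=0$ for $s\geq\ell$. We claim that for every $s\in\R$
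\begin{equation}\label{eq:negative}
Q-R'-\pi(x-s)^2\leq0\quad\text{on }\phi_{t(s)}(K')\,.
\end{equation}
At a point with $|x-s|\geq\ell$ this follows from $\pi\ell^2\geq\max_{\mathcal T}Q$. If a point of $\phi_{t(s)}(K')$ has $|x-s|<\ell$, then $|s|<\ell$ by the last two inclusions in \eqref{eq:thick}. Hence $|x|<2\ell$, and $Q<R'$ by the first inclusion.

The functions $Q\circ\phi_t$ are bounded by a common multiple of $1+|z|^2$. So there is a function $G$, admissible for $K$, with $G\geq Q\circ\phi_t$ outside $K'$ for all $t$. Put $G_t=G\circ\phi_t^{-1}$ and $\cA_t=\cA_{G_t}$. Then $G_1=G$, and all the $G_t$ equal $b|z|^2$ outside one compact set. By \eqref{eq:negative} and the choice of $G$,
\begin{equation}\label{eq:lower}
G_{t(s)}\geq Q-R'-\pi(x-s)^2\quad\text{on }\C^n\,,\text{ for all }s\in\R\,.
\end{equation}

\medskip\noindent\tb{Step 2: the action estimate.} Let $e_1,\dots,e_n$ be the standard basis of $\C^n$. Let $V\subset\mathbb E^+$ be the complex span of the $k$ loops $e^{2\pi ij\tau}e_l$ with $1\leq l\leq m$ and $1\leq j\leq v_l$, and let $L=\mathbb E^-\oplus\mathbb E^0\oplus V$. For a loop $z=(w,\zeta)\in L$, where $\zeta=x+iy$, let $s(z)=\int_0^1x\,d\tau$. Denoting by $w_{l,j}$ the Fourier coefficients of $w_l$, we have
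$$\area(w)=\pi\sum_l\sum_{j\leq v_l}j|w_{l,j}|^2\leq\pi\sum_l\sum_jv_l|w_{l,j}|^2=\int_0^1Q(z)\,d\tau\,.$$
Since $\zeta$ has no positive modes,
$$\area(\zeta)\leq-\pi\sum_{j<0}|\zeta_j|^2=-\pi\int_0^1|\zeta-\zeta_0|^2\,d\tau\leq-\pi\int_0^1(x-s(z))^2\,d\tau\,.$$
Adding these inequalities and using \eqref{eq:lower}, we obtain
\begin{equation}\label{eq:estimate}
\cA_{t(s(z))}(z)\leq R'\quad\text{for all }z\in L\,.
\end{equation}

\medskip\noindent\tb{Step 3: a common regular value.} The map $\phi_t$ sends the $1$-periodic orbits of $G$ bijectively to those of $G_t$ and preserves their actions. So all the $\cA_t$ have the same set of critical values. This set has measure zero, by the following standard argument. Let $\chi^\tau$ be the flow of $G$, and for $a\in\C^n$ consider the loop $z_a(\tau)=\chi^\tau(a)+\tau(a-\chi^1(a))$, $0\leq\tau\leq1$. Each critical value of $\cA_G$ is a critical value of the smooth function $a\mapsto\cA_G(z_a)$, and Sard's theorem applies. Fix a common regular value $c\in(R',R)$.

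We claim that there is $\delta>0$ such that
\begin{equation}\label{eq:PS}
\|\nabla\cA_t(z)\|\geq\delta\quad\text{whenever }\cA_t(z)=c\,,\ t\in[0,1]\,.
\end{equation}
Indeed, $\nabla\cA_t(z)=\mathcal Lz-\iota^*\nabla(G_t-b|\cdot|^2)(z)$, where $\mathcal Lz=z^+-z^--2b\,\iota^*z$. The operator $\mathcal L$ is diagonal in the Fourier basis, and it is invertible because $b\notin\pi\Z$. The second term ranges in a precompact set, since $\nabla(G_t-b|\cdot|^2)$ is uniformly bounded and $\iota^*$ is compact. Hence a sequence $(t_\nu,z_\nu)$ with $\cA_{t_\nu}(z_\nu)=c$ and $\nabla\cA_{t_\nu}(z_\nu)\to0$ would have a convergent subsequence. The limit would be a critical point of some $\cA_t$ at level $c$, which is impossible.

\medskip\noindent\tb{Step 4: transport.} Choose $\beta$ with $\beta\delta^2>\sup|\partial_tG_t|$, and consider the equation
$$\frac{dz}{dt}=-\beta\,\nabla\cA_t(z)$$
on $\mathbb E$. Its right-hand side is continuous in $(t,z)$ and uniformly Lipschitz in $z$. Let $\Theta_t\colon\mathbb E\to\mathbb E$ be its evolution from time $t$ to time $1$. The map $\Theta_t$ is equivariant, and $\Theta_t(z)$ is continuous in $(t,z)$. By \eqref{eq:PS}, whenever a solution satisfies $\cA_t(z(t))=c$, we have
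$$\frac d{dt}\cA_t(z(t))\leq\sup|\partial_tG_t|-\beta\delta^2<0\,.$$
So a solution starting below the level $c$ never reaches it, and $\Theta_t$ maps $\{\cA_t<c\}$ into $\{\cA_G<c\}$. Define
$$\Theta\colon L\to\mathbb E\,,\qquad\Theta(z)=\Theta_{t(s(z))}(z)\,.$$
This map is continuous, and it is equivariant because $s$ is invariant. By \eqref{eq:estimate}, we have $\cA_G<c$ on the invariant set $\xi=\Theta(L)$.

\medskip\noindent\tb{Step 5: conclusion.} Let $h\in\Gamma$. We check that $\Psi=h\circ\Theta$ satisfies the three conditions of Lemma \ref{lem:intersection}. By Gronwall's inequality, applied forward and backward in time, the ratio of $1+\|\Theta_t(z)\|$ to $1+\|z\|$ lies between two positive constants independent of $t$ and $z$. Since $h$ is the identity outside a bounded set, this gives (ii).

By \eqref{eq:gradient} and variation of constants,
$$\Theta_t(z)=e^{-\beta(1-t)}z^++z^0+e^{\beta(1-t)}z^-+\iota^*r(t,z)\,,$$
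where $r(t,z)$ is bounded in $L^2$ for $z$ in a bounded set. For $z\in L$ the first two terms lie in the finite-dimensional space $V\oplus\mathbb E^0$, and $\iota^*$ is compact. So $\Theta$ has the form required in (i), and by \eqref{eq:Gamma} so does $h\circ\Theta$.

Finally, the maps $z\mapsto\Theta_{1-\lambda+\lambda t(s(z))}(z)$, $0\leq\lambda\leq1$, restrict to a proper homotopy of self-maps of $\mathbb E^0$ from the identity to $\Theta|_{\mathbb E^0}$. The map $h|_{\mathbb E^0}$ is the identity outside a compact set. This gives (iii).

The lemma shows that $\ind(h(\xi)\cap S^+)\geq k$ for every $h\in\Gamma$. Therefore
$$c_k(K)\leq\sup_\xi\cA_G\leq c<R\,,$$
and the proof is complete.\qed

\end{document}
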